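\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Touch}{\operatorname{Touch}}
\newcommand{\ind}{\operatorname{index}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bn}{\overline\nabla}
\newcommand{\wM}{\widetilde M}
\newcommand{\mc}{\mathcal}

\title[Properness of min-max hypersurfaces]{Properness of min-max free boundary minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the two conjectures of Li and Zhou on the properness of min-max free boundary minimal hypersurfaces. For every $k$ there is a ball in Euclidean space, with real analytic boundary, whose first $k$ widths are realized only by multiples of a disk that touches the boundary at its center. In a generic analytic domain, all free boundary minimal hypersurfaces are properly embedded. We also show what separates the two cases: in every compact manifold with boundary of dimension three to seven, each width is realized by a hypersurface whose non-proper components are all degenerate. The main tool is a mean value inequality at touching points.
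\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Let $(M^{n+1},\partial M,g)$ be a compact connected Riemannian manifold with boundary, where $n\ge2$. A \emph{free boundary minimal hypersurface} (FBMH) is a compact embedded minimal hypersurface $\Sigma\subset M$ whose boundary lies on $\partial M$ and which is orthogonal to $\partial M$ along $\partial\Sigma$. If $\partial M$ is not mean convex, the interior of $\Sigma$ may also meet $\partial M$, tangentially. These points form the \emph{touching set} $\Touch(\Sigma)$, and $\Sigma$ is \emph{proper} if there are none. We call $\Sigma$ \emph{degenerate} if it, or its two-sided double cover, has a non-trivial Jacobi field. We write $|\Sigma|$ for its area and $\omega_k(M,g)$ for the $k$-width (see \S\ref{sec:pre}).

For $n\le6$, Li-Zhou \cite{LZ} completed Almgren's program \cite{Alm} by producing a FBMH in every such $M$. Guang-Wang-Zhou \cite{GWZ} and Wang \cite{W1} proved compactness and generic finiteness. Guang-Li-Wang-Zhou \cite{GLWZ} bounded the Morse index, and Wang \cite{W2} showed that there are always infinitely many FBMHs. All these theorems allow touching, which is the main difficulty in several of them. For generic Riemannian metrics it does not occur for the widths, by Sun-Wang-Zhou \cite{SWZ}.

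Is touching a real feature of min-max solutions, or a defect of the method? Li and Zhou \cite[\S1.1]{LZ} made two conjectures.
\begin{enumerate}[(A)]
\item There is a compact smooth domain in $\R^{n+1}$ in which every one-parameter min-max FBMH is non-proper.
\item In a generic compact domain of $\R^{n+1}$ with analytic boundary, every min-max FBMH is proper.
\end{enumerate}

Our first theorem proves (A), for any prescribed number of parameters. Let $D=\{(x,0)\in\R^n\times\R:|x|\le1\}$.

\begin{theorem}\label{thm:example}
Let $n\ge2$ and $k\ge1$. There is a compact domain $\Omega\subset\R^{n+1}$, diffeomorphic to a ball and with real analytic boundary, such that:
\begin{enumerate}[(i)]
\item $D$ is a FBMH in $\Omega$, and $\Touch(D)=\{0\}$;
\item $D$ is the only connected FBMH in $\Omega$ of area at most $k|D|$, even among immersed ones;
\item if $n\le6$, then $\omega_j(\Omega)=j|D|$ for $1\le j\le k$. This width is realized only by $D$ with multiplicity $j$, and the one-parameter min-max hypersurface of \cite{LZ} is $D$.
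\end{enumerate}
\end{theorem}

The disk in this example is degenerate. Our second theorem shows that this is forced, for every metric and every width.

\begin{theorem}\label{thm:main}
Let $3\le n+1\le7$, let $g$ be any smooth metric on $M$, and let $k\ge1$. There are disjoint connected FBMHs $\Sigma_i$ and positive integers $m_i$ with
\[
\omega_k(M,g)=\sum_i m_i|\Sigma_i|,\qquad \sum_i\ind(\Sigma_i)\le k,
\]
such that every non-degenerate $\Sigma_i$ is proper, is two-sided, and has $m_i=1$.
\end{theorem}

Since $\omega_k\to\infty$, we obtain the following consequence. Its hypothesis does not exclude non-proper FBMHs.

\begin{corollary}\label{cor:bumpy}
Suppose that $3\le n+1\le 7$ and that no FBMH in $(M,g)$ is degenerate. Then every width is realized by a proper two-sided FBMH with multiplicity one. In particular, $M$ contains infinitely many proper FBMHs.
\end{corollary}

To state (B), let $\Omega\subset\R^{n+1}$ be a compact smooth domain with outward normal $\nu$. Let $\mathfrak B$ be a separable Fr\'echet space of functions on $\partial\Omega$, included continuously and densely in $C^\infty(\partial\Omega)$. For $f$ in a neighborhood $\mc U$ of $0$ in $\mathfrak B$, let $\Omega_f$ be the domain bounded by $\{x+f(x)\nu(x):x\in\partial\Omega\}$. One may take $\mathfrak B=C^\infty(\partial\Omega)$. If $\partial\Omega$ is analytic, one may take the restrictions of real entire functions, with the quotient topology. Then every $\partial\Omega_f$ is analytic.

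\begin{theorem}\label{thm:generic}
For all $f$ in a residual subset of $\mc U$, every FBMH in $\Omega_f$ is proper and non-degenerate. If $n\le6$, then $\Omega_f$ contains infinitely many FBMHs, but only finitely many under given bounds on area and index.
\end{theorem}

\begin{remark}
Let us compare these results with earlier work. Li and Zhou suggested that a long, slowly narrowing tube with a finger pushed into one end should verify (A). Our domain has this shape, and Theorem \ref{thm:main} shows that the shape alone is not enough. The identity $\omega_j=j|D|$ is a free boundary counterpart of the higher multiplicity examples of Wang-Zhou \cite{WZ} on spheres. The genericity theorems of \cite{ACS,GLWZ,SWZ} vary the Riemannian metric, so they do not apply to Euclidean domains. Theorem \ref{thm:generic} adapts the method of White \cite{Wh} and Ambrozio-Carlotto-Sharp \cite{ACS} to variations of the boundary alone. Theorem \ref{thm:main} uses the generic theorem of \cite{SWZ} as an input.

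We do not decide whether every $(M,g)$ contains a proper FBMH. By Theorem \ref{thm:example}, such a statement cannot hold with area at most a fixed multiple of $\omega_1$.
\end{remark}

\subsection{A mean value inequality}
Theorem \ref{thm:main} rests on Theorem \ref{thm:jacobi} below. Roughly speaking, it says this: \emph{if a perturbation of the metric pushes a non-degenerate FBMH out of $M$ at a touching point, then no FBMH of bounded index survives near it, with any multiplicity.}

Following Simon \cite{Si2} and Sharp \cite{Sh}, we normalize the heights of the sheets of a converging sequence and look for a Jacobi field. Near a touching point, small necks may join the sheets to $\partial M$ and create a pole in the limit. For a fixed metric, Wang \cite{W1} excluded this by a one-sided Harnack inequality on balls with many holes. We estimate instead the average depth of all the sheets together. This does not require locating the necks, it allows the metric to vary, and it is the same in all dimensions. It also gives a short proof of the degeneracy theorem of \cite{GWZ,W1}.

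\subsection{Outline of the proofs}
For Theorem \ref{thm:main}, we perturb $g$ so as to push finitely many non-degenerate, non-proper FBMHs out of $M$. By Theorem \ref{thm:jacobi}, the min-max hypersurfaces of the perturbed metrics cannot converge to any of them. A diagonal argument removes all of them.

For Theorem \ref{thm:example}, let $F$ be the upward force that the boundary exerts on a connected FBMH $\Gamma$. If $F>0$, then $\Gamma$ must reach the lower boundary to balance it. We show that a hypersurface of bounded area can then climb to a height $h$ only if $h^{2n-1}\le CF$. But the wall of our tube is so close to vertical that $F\ll h^{2n-1}$. So $F=0$, and this forces $\Gamma=D$.

\medskip
Section \ref{sec:pre} fixes notation and lists the results that we quote. Section \ref{sec:jacobi} proves Theorem \ref{thm:jacobi}, and Section \ref{sec:width} deduces Theorem \ref{thm:main}. Theorems \ref{thm:example} and \ref{thm:generic} are proved in Sections \ref{sec:example} and \ref{sec:generic}.

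\section{Preliminaries}\label{sec:pre}
We regard $M$ as a domain in a closed manifold $\wM$, and we extend all metrics to $\wM$. The outward unit normal of $\partial M$ is $\nu$. Along the boundary of a FBMH it equals the outward conormal. The touching set is compact and disjoint from $\partial\Sigma$. By unique continuation, two connected FBMHs that share an open set are equal.

The second variation of a FBMH $\Sigma$ with local unit normal $\mathbf n$ is
\[
Q(u)=\int_\Sigma\big(|\nabla u|^2-(|A|^2+\mathrm{Ric}(\mathbf n,\mathbf n))u^2\big)-\int_{\partial\Sigma}\mathrm{II}(\mathbf n,\mathbf n)u^2,
\]
where $\mathrm{II}$ is the second fundamental form of $\partial M$. As in \cite{GWZ}, the \emph{index} counts negative directions supported away from $\Touch(\Sigma)$.

\begin{definition}
A \emph{Jacobi field} is a smooth normal field $u$ on all of $\Sigma$ with
\[
Lu:=\Delta u+(|A|^2+\mathrm{Ric}(\mathbf n,\mathbf n))u=0\ \text{ on }\Sigma,\qquad \partial_\nu u=\mathrm{II}(\mathbf n,\mathbf n)u\ \text{ on }\partial\Sigma .
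\]
A connected FBMH is \emph{non-degenerate} if neither it nor, in the one-sided case, its two-sided double cover has a non-trivial Jacobi field.
\end{definition}

Let $\Sigma$ be non-degenerate and let $g'$ be close to $g$. The implicit function theorem (cf. \cite{ACS}) gives a unique $g'$-minimal hypersurface $\Sigma(g')\subset\wM$ smoothly close to $\Sigma$ that has boundary on $\partial M$ and is orthogonal to $\partial M$ there. It depends differentiably on $g'$. \emph{It may leave $M$ near $\Touch(\Sigma)$.}

If $\Gamma$ is a FBMH with $|\Gamma|\le\Lambda$, the monotonicity formula \cite{GLZ,LZ} gives
\begin{equation}\label{eq:density}
C^{-1}s^n\le|\Gamma\cap B_s(y)|\le Cs^n\qquad(y\in\Gamma,\ 0<s\le s_0).
\end{equation}
The first variation formula, applied to an extension of $\nu$, gives
\begin{equation}\label{eq:trace}
\int_{\partial\Gamma}f\le C\int_\Gamma(|\nabla f|+f)\qquad(f\ge0).
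\end{equation}
The constants are uniform along a smoothly converging sequence of metrics.

\begin{theorem}[\cite{GWZ}; see also \cite{GLWZ}]\label{thm:cpt}
Let $n\le6$ and let $g_j\to g$ smoothly. Let $\Gamma_j$ be FBMHs in $(M,g_j)$ with area at most $\Lambda$ and index at most $I$. Then a subsequence converges, as varifolds and in the Hausdorff sense, to a FBMH of $(M,g)$ with integer multiplicities and index at most $I$. Away from a finite set $\mc W$, the convergence is smooth and graphical.
\end{theorem}

Let $\mc Z$ be the space of mod $2$ relative cycles of the form $\partial E$, where $E\subset M$ has finite perimeter and the part of $\partial E$ in $\partial M$ is discarded. The double cover $E\mapsto\partial E$ defines a class $\lambda\in H^1(\mc Z;\mathbb Z_2)$. A \emph{$k$-sweepout} is a flat-continuous map $\Phi$ from a finite complex to $\mc Z$, without concentration of mass, such that $\Phi^*\lambda^k\neq0$. The width $\omega_k(M,g)$ is the infimum over $k$-sweepouts of the largest mass of a slice. It is continuous in $g$ and tends to infinity with $k$ \cite{LMN}.

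Let $\mc R_k(g)$ be the set of varifolds of mass $\omega_k(M,g)$ given by a FBMH of index at most $k$ with integer multiplicities. By Theorem \ref{thm:cpt}, if $g_j\to g$, then any sequence $V_j\in\mc R_k(g_j)$ has a subsequential limit in $\mc R_k(g)$.

\begin{theorem}\label{thm:realize}
Let $n\le 6$.
\begin{enumerate}[(a)]
\item {\rm(\cite{GLWZ})} $\mc R_k(g)$ is non-empty for every $g$.
\item {\rm(\cite{SWZ})} For a $C^\infty$-generic metric $g$, some element of $\mc R_k(g)$ is two-sided and has multiplicity one.
\end{enumerate}
\end{theorem}

\section{Existence of Jacobi fields}\label{sec:jacobi}
\begin{theorem}\label{thm:jacobi}
Let $\Gamma_j\subset(M,g_j)$ converge as in Theorem \ref{thm:cpt}, and let $\Sigma$ be a non-degenerate component of the limit. Put $\Sigma_j=\Sigma(g_j)$ and
\[
\delta_j=\max_{\Sigma_j}\dist(\cdot,M),\qquad e_j=\max_{\Touch(\Sigma)}\dist(\cdot,\Sigma_j),
\]
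with $e_j=0$ if $\Sigma$ is proper. Suppose that $e_j\le C_0\delta_j$ for a constant $C_0$. Then, for large $j$, $\Gamma_j$ coincides with $\Sigma_j$ in a fixed neighborhood of $\Sigma$. In particular $\delta_j=0$.
\end{theorem}

The hypothesis holds when $\Sigma$ is proper and when $g_j=g$, since then $e_j=0$. The second case is the degeneracy theorem of \cite{GWZ,W1}.

\subsection{The height function}
We discard the part of $\Gamma_j$ that is not close to $\Sigma$. If $\Sigma$ is one-sided, we lift everything to the double cover of a tubular neighborhood. So we may assume that $\Sigma$ is two-sided. We suppose that $\Gamma_j\ne\Sigma_j$ along a subsequence, and we seek a contradiction. We usually omit the index $j$, which is always taken large.

Extend $\Sigma_j$ slightly across $\partial M$ near $\partial\Sigma_j$, so that the extensions converge smoothly. Let $z$ be the signed $g_j$-distance to this extension. Let $d$ be the signed distance to $\partial M$, positive inside $M$. We write $\bn,\overline\Delta$ for the ambient operators and $\nabla,\Delta$ for those of $\Gamma$. Note that $\sup_\Gamma|z|\to0$.

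Since $\Gamma$ is minimal, $\Delta z=\overline\Delta z-\bn^2z(\mathbf n,\mathbf n)$. Here $\overline\Delta z$ vanishes on $\Sigma_j$, and $\bn^2z(\bn z,\cdot)=0$. Also $\langle\bn z,\nu\rangle$ vanishes on $\partial\Sigma_j$. Hence
\begin{equation}\label{eq:z}
|\Delta z|\le C(|z|+|\nabla z|^2)\ \text{ on }\Gamma,\qquad |\partial_\nu z|\le C|z|\ \text{ on $\partial\Gamma$ near }\partial\Sigma .
\end{equation}
Whenever we work near a point of $\Touch(\Sigma)$, we choose the sign of $z$ so that $\bn z$ points into $M$. Near such a point,
\begin{equation}\label{eq:sign}
\partial_\nu z\le-\tfrac12\quad\text{on }\partial\Gamma .
\end{equation}

Fix a small $r>0$. We require that the balls $B_{40r}(q)$, $q\in\mc W\cap\Sigma$, are disjoint. We also require that such a ball misses $\partial M$ if $q\notin\partial M$, and misses $\Touch(\Sigma)$ if $q\in\partial\Sigma$. Finally, the relevant boundary estimate in \eqref{eq:z} or \eqref{eq:sign} should hold in each ball. Below, $C$ is independent of $j$ and $r$, and we decrease $r$ finitely many times. Set
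\[
\theta'=\sup\Big\{|z(y)|:y\in\Gamma\setminus\bigcup_{q}B_r(q)\Big\},\qquad \theta=\theta'+\delta+e .
\]
Then $\theta\to0$. Moreover $\theta>0$. Indeed, by \eqref{eq:density} no component of $\Gamma$ lies in a ball $B_r(q)$. So $\theta=0$ would give $\Gamma=\Sigma_j$ by unique continuation.

\begin{claim}\label{cl:max}
Let $q\in\mc W\cap\Sigma$. Then $z\le4\theta'$ on $\Gamma\cap B_r(q)$. If $q\notin\Touch(\Sigma)$, then also $z\ge-4\theta'$ there.
\end{claim}
\begin{proof}
Let $v=z+Kz^2$ with $K$ a large constant. On $\{z>0\}$ we have $z\le v\le2z$, and \eqref{eq:z} gives $\Delta v\ge-Cv$. If $q\in\partial\Sigma$, we also have $\partial_\nu v\le Cv$ there.

Let $\rho=\dist(\cdot,q)$ and $\phi=1-K_1d-K_2\rho^2$, where the term $K_1d$ is included only if $q\in\partial\Sigma$. Choose $K_1\gg C$, then $K_2\gg K_1$, then $r$ small. On $\Gamma\cap B_r(q)$ we get $\frac12\le\phi\le1$ and $\Delta\phi<-C$. If $q\in\partial\Sigma$, we also get $\partial_\nu\phi>C$.

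Suppose that $v/\phi$ has a positive maximum $\mu$ on $\Gamma\cap\overline B_r(q)\cap\{z\ge0\}$, at a point inside the ball. If this is an interior point of $\Gamma$, then $\Delta v\le\mu\Delta\phi<-Cv$, which is impossible. If it lies on $\partial\Gamma$, then $\partial_\nu v\ge\mu\,\partial_\nu\phi$. For $q\in\partial\Sigma$ this contradicts $\partial_\nu v\le Cv$. For $q\in\Touch(\Sigma)$ it contradicts \eqref{eq:sign}, because $\mu\to0$.

So a positive maximum is attained on $\partial B_r(q)$, and $z\le4\theta'$. If $q\notin\Touch(\Sigma)$, the same argument applies to $-z$.
\end{proof}

\subsection{The mean value inequality}
At a touching point, the lower bound is replaced by a bound on averages.

\begin{claim}\label{cl:mean}
Let $q\in\mc W\cap\Touch(\Sigma)$, and let $q_j$ be the point of $\Sigma_j$ nearest to $q$. Put $w=5\theta-z$. Then $w\ge\theta$ on $\Gamma\cap B_{16r}(q_j)$, and
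\[
s^{-n}\int_{\Gamma\cap B_s(q_j)}w\le C\theta\qquad\text{for }\sqrt\theta\le s\le 2r .
\]
\end{claim}
\begin{proof}
The bound $w\ge\theta$ follows from Claim \ref{cl:max}. It implies $|z|\le6w$. Write $B_s=B_s(q_j)$, $\rho=\dist(\cdot,q_j)$ and $X=\rho\bn\rho$.

\smallskip
\noindent{\bf Step 1: pointwise bounds.}
The restriction of $d$ to $\Sigma_j$ is bounded in $C^2$. It is at least $-\delta$, and it is at most $e$ at $q_j$. So its gradient at $q_j$ has length at most $C\sqrt\theta$. Therefore
\[
|\bn d-\bn z|\le C(\sqrt\theta+\rho),\qquad |d-z|\le C(\theta+\rho^2).
\]
We also have $d\ge0$ on $\Gamma$, $\nu=-\bn d$ on $\partial\Gamma$, and $\langle X,\bn z\rangle=z+O(\rho^2)$. Thus, for $\sqrt\theta\le s\le4r$,
\begin{equation}\label{eq:pt}
w+|\langle X,\bn z\rangle|\le Cs^2\ \text{ on }\Gamma\cap B_{2s},\qquad|\langle X,\nu\rangle|\le Cs^2\ \text{ on }\partial\Gamma\cap B_{2s}.
\end{equation}
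By \eqref{eq:z} and \eqref{eq:sign},
\begin{equation}\label{eq:w}
\Delta w\le C(w+|\nabla w|^2),\qquad\partial_\nu w\ge\tfrac12 .
\end{equation}

\noindent{\bf Step 2: energy and boundary area.}
We show that, for the same range of $s$,
\begin{equation}\label{eq:cacc}
\int_{\Gamma\cap B_s}|\nabla w|^2+s^2|\partial\Gamma\cap B_s|\le C\int_{\Gamma\cap B_{2s}}w .
\end{equation}
Let $G=\rho^2/s^2+Kw$. By \eqref{eq:pt} and \eqref{eq:w}, we can fix $K$ so that $\partial_\nu G\ge0$ on $\partial\Gamma\cap B_{2s}$. For small $r$ we have $Kw\le1$ on $\Gamma\cap B_{2s}$.

Let $\zeta=\eta(G)$, where $\eta$ is smooth and non-increasing, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Then $\zeta=1$ on $\Gamma\cap B_s$ and $\zeta$ is supported in $B_{2s}$. Moreover $\partial_\nu\zeta\le0$ and $|\Delta\zeta|\le Cs^{-2}$.

Next let $v=w-aw^2/s^2$, where the constant $a>0$ is so small that $aw\le s^2/4$ on $\Gamma\cap B_{2s}$. Then $0\le v\le w$ and $\partial_\nu v\ge\frac14$. For small $r$, \eqref{eq:w} gives
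\[
\Delta v\le Cw-as^{-2}|\nabla w|^2 .
\]
By Green's identity,
\[
\int_\Gamma(\zeta\Delta v-v\Delta\zeta)=\int_{\partial\Gamma}(\zeta\,\partial_\nu v-v\,\partial_\nu\zeta)\ge\frac14\int_{\partial\Gamma}\zeta .
\]
These two inequalities imply \eqref{eq:cacc}.

\smallskip
\noindent{\bf Step 3: monotonicity.}
Fix a smooth non-increasing function $\varphi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We abbreviate $\varphi=\varphi(\rho/s)$ and $\varphi'=\varphi'(\rho/s)$, and we set
\[
I(s)=s^{-n}\int_\Gamma w\varphi .
\]
The first variation formula for the vector field $w\varphi X$ gives
\begin{align*}
s^{n+1}I'(s)={}&\int_\Gamma\varphi\langle X,\nabla w\rangle+\int_\Gamma w\varphi\,(\dv_\Gamma X-n)\\
&-\int_\Gamma w\,\frac\rho s\,\varphi'\langle\bn\rho,\mathbf n\rangle^2-\int_{\partial\Gamma}w\varphi\langle X,\nu\rangle .
\end{align*}
We estimate the four terms for $\sqrt\theta\le s\le4r$.

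For the first, write $\varphi X=-\bn\psi$ with $\psi=s^2\int_{\rho/s}^\infty t\varphi(t)\,dt$. Then $0\le\psi\le s^2$, and $\psi$ is supported in $\overline B_s$. By \eqref{eq:w}, the first term equals
\[
\int_\Gamma\psi\Delta w-\int_{\partial\Gamma}\psi\,\partial_\nu w\le Cs^2\int_{\Gamma\cap B_s}(w+|\nabla w|^2).
\]
In the second term, $|\dv_\Gamma X-n|\le Cs^2$. In the third, $s/2\le\rho\le s$, so \eqref{eq:pt} gives
\[
|\langle\bn\rho,\mathbf n\rangle|\le|\langle\bn\rho,\bn z\rangle|+|\nabla z|\le Cs+|\nabla w| .
\]
As $w\le Cs^2$, the second and third terms obey the same bound as the first. By \eqref{eq:pt}, the fourth is at most $Cs^4|\partial\Gamma\cap B_s|$. Now \eqref{eq:cacc} yields
\[
I'(s)\le Cs\,I(4s)\qquad(\sqrt\theta\le s\le4r).
\]

By \eqref{eq:pt} and \eqref{eq:density}, $I(\sqrt\theta)\le C\theta$. On $\Gamma\cap(B_{16r}\setminus B_{2r})$ we have $w\le6\theta$, so $I(s)\le I(4r)+C\theta$ for $4r\le s\le16r$. Hence $S=\sup_{[\sqrt\theta,16r]}I$ satisfies $S\le C\theta+Cr^2S$. For small $r$ we conclude that $S\le C\theta$, which proves the claim.
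\end{proof}

\subsection{Proof of Theorem \ref{thm:jacobi}}
Over compact subsets of $\Sigma\setminus\mc W$, the hypersurface $\Gamma_j$ consists of $m$ ordered sheets. On each sheet, $z$ solves a linear elliptic boundary problem whose coefficients converge to those of the Jacobi problem of $\Sigma$.

Claims \ref{cl:max} and \ref{cl:mean}, with local elliptic estimates, bound $z/\theta$ on each such compact set. Along a subsequence, the restrictions of $z/\theta$ to the sheets therefore converge to solutions $u^1,\dots,u^m$ of the Jacobi problem on $\Sigma\setminus\mc W$.

These solutions are bounded. Near a point of $\mc W\setminus\Touch(\Sigma)$ this is Claim \ref{cl:max}. Near $q\in\mc W\cap\Touch(\Sigma)$, Claim \ref{cl:mean} gives $s^{-n}\int_{\Sigma\cap B_s(q)}|u^i|\le C$ for all small $s$. The interior estimate on annuli then bounds $u^i$.

Points have zero capacity in $\Sigma$, so each $u^i$ extends to a Jacobi field on $\Sigma$. By non-degeneracy, $u^i=0$. Thus $\theta'=o(\theta)$. Since $e\le C_0\delta$, it follows that
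\begin{equation}\label{eq:small}
\delta>0,\qquad\theta'=o(\delta).
\end{equation}

Let $x_j\in\Sigma_j$ be a point where $d=-\delta$. After passing to a subsequence, $x_j\to q\in\Touch(\Sigma)$. The point $x_j$ minimizes $d$ on $\Sigma_j$, so $\bn d=\bn z$ at $x_j$. Hence $z\ge d+\delta-C\dist(\cdot,x_j)^2$ near $q$. Combining this with Claim \ref{cl:max} and \eqref{eq:small}, we find that
\[
\delta-C\dist(\cdot,x_j)^2\le z\le\delta/4\qquad\text{on $\Gamma$, in a fixed neighborhood of }q .
\]
Let $R=\dist(x_j,\Gamma)$, which tends to $0$. The last inequality gives $\delta\le CR^2$, and then $|z|\le CR^2$ on $\Gamma\cap B_{4R}(x_j)$. So $\Gamma$ is very flat at scale $R$ and yet has a hole of radius $R$. We show that this cannot happen.

Rescale by $1/R$ about $x_j$. By \eqref{eq:density} and \eqref{eq:trace}, the areas and the boundary areas are locally bounded. A subsequence converges to a varifold $V$ in $B_4\subset\R^{n+1}$ supported in the hyperplane $P=\{z=0\}$. Its first variation is $\delta V(Y)=-\int\langle Y,\partial_z\rangle\,d\sigma$ for a measure $\sigma$ on $P$.

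Testing with $Y=z\zeta\,\partial_z$, for cutoff functions $\zeta$, shows that the tangent plane of $V$ is $P$ almost everywhere. Testing with horizontal fields then shows that $V$ is a constant multiple of $P\cap B_4$ (the constancy theorem, \cite{Si1}). But $V$ has no mass in $B_1$, and $V\neq0$ by \eqref{eq:density}. This contradiction proves the theorem.\qed

\section{Properness of the non-degenerate components}\label{sec:width}
We first construct the perturbation.

\begin{lemma}\label{lem:push}
Let $S_1,\dots,S_l$ be distinct, connected, non-degenerate and non-proper FBMHs in $(M,g)$. There are $\psi\in C^\infty(\wM)$ and $c>0$ such that, for all small $t>0$, each $S_i(e^{2t\psi}g)$ has a point at distance at least $ct$ from $M$.
\end{lemma}
\begin{proof}
Fix $p_i\in\Touch(S_i)$. By unique continuation, the other hypersurfaces meet $S_i$ in a nowhere dense set. So we can choose disjoint small balls $B^i\subset\wM$ centered on $S_i$, where $B^i$ avoids $p_i$, $\partial S_i$ and every $S_{i'}$ with $i'\ne i$.

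Let $\chi$ be a normal field on $S_i$ with compact support in $B^i$. Choose $\psi_i$ supported in $B^i$ with $\psi_i=0$ and $n\bn\psi_i=\chi$ on $S_i$. Put $\psi=\sum_i\psi_i$. The initial velocity $u$ of $S_i(e^{2t\psi}g)$ solves $Lu=\chi$ with the homogeneous boundary condition. Thus
\[
\langle u(p_i),\nu(p_i)\rangle=\int_{S_i}\langle\mc G,\chi\rangle,
\]
where $\mc G$ is the Green's function of this problem with pole at $p_i$.

The field $\mc G$ is a non-trivial solution of $L\mc G=0$ on the connected set $S_i\setminus\{p_i\}$. So it does not vanish identically on $S_i\cap B^i$, and we can choose $\chi$ to make the integral positive. Then $p_i$ leaves $M$ with positive speed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A non-degenerate FBMH is isolated in the smooth topology. Hence the connected, non-degenerate, non-proper FBMHs of $(M,g)$ form an at most countable list $S_1,S_2,\dots$.

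\begin{claim}\label{cl:finite}
For each $l$ there is $V^l\in\mc R_k(g)$ such that no $S_i$ with $i\le l$ is a component of $V^l$, and every proper non-degenerate component of $V^l$ is two-sided with multiplicity one.
\end{claim}

Take $\psi$ from Lemma \ref{lem:push}, with $\psi=0$ if the list is empty, and let $t_j\downarrow0$. Choose metrics $g_j$ that satisfy Theorem \ref{thm:realize}(b) on $M$, with
\[
\|g_j-e^{2t_j\psi}g\|_{C^j(\wM)}\le t_j^2 .
\]
Let $\Gamma_j\in\mc R_k(g_j)$ be two-sided with multiplicity one, and let $V^l\in\mc R_k(g)$ be a subsequential limit.

Suppose that $S_i$, with $i\le l$, is a component of $V^l$. Then $\delta_j\ge ct_j/2$ and $e_j\le Ct_j$. So Theorem \ref{thm:jacobi} applies and gives $\delta_j=0$, which is absurd.

If $\Sigma$ is a proper non-degenerate component of $V^l$, then Theorem \ref{thm:jacobi} gives $\Gamma_j=\Sigma(g_j)$ near $\Sigma$. So $\Sigma$ is two-sided and has multiplicity one. This proves the claim.

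Now let $V\in\mc R_k(g)$ be a subsequential limit of the $V^l$, and let $\Sigma$ be a non-degenerate component of $V$. Apply Theorem \ref{thm:jacobi}, with the fixed metric $g$, to the supports of the $V^l$. For large $l$ in the subsequence, $\Sigma$ is a component of $V^l$ and is the only one near $\Sigma$. So it has the same multiplicity in $V^l$ as in $V$.

By Claim \ref{cl:finite}, $\Sigma$ is none of the $S_i$, so it is proper. By the same claim, it is two-sided and has multiplicity one.
\end{proof}

\section{A domain with non-proper min-max hypersurfaces}\label{sec:example}
We write points of $\R^{n+1}$ as $(x,z)\in\R^n\times\R$, and we denote the last component of $\nu$ by $\nu_z$. In this section $C$, $c$ and $a_0$ are positive constants that depend only on $n$.

\subsection{The domain}
Let $\ell\ge1$ be large and $\epsilon>0$ small, and put $J=[-2,\ell+4]$. Choose a polynomial $\gamma$ with
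\[
\gamma(0)=0,\qquad \gamma(\ell)<\epsilon,\qquad 0<\gamma'<2\ \text{ on }J,\qquad\gamma'>\tfrac12\ \text{ on }J\setminus(0,\ell).
\]
Smooth functions with these properties exist, and the inequalities are open conditions in $C^1(J)$. So a polynomial exists as well. Note that $\gamma(-2)<-1$ and $\gamma(\ell+4)>2$. Define
\[
y=1-|x|^2,\qquad G=\gamma(z)-y,\qquad P=G^{2n+2}-y,
\]
\[
\Omega=\{(x,z)\in\R^n\times J:P\le0\}.
\]
The map $(x,z)\mapsto(x,G)$ is an analytic diffeomorphism from $\Omega$ onto the smooth convex body $\{|x|^2+G^{2n+2}\le1\}$. So $\Omega$ is a ball with analytic boundary, contained in $\{|x|\le1\}$.

\begin{lemma}\label{lem:domain}
If $\epsilon$ is small, depending only on $n$, then the following hold.
\begin{enumerate}[(a)]
\item $D$ is a FBMH in $\Omega$ with $\Touch(D)=\{0\}$.
\item On $\partial\Omega$, the function $\nu_z$ vanishes exactly on $\partial D$. Where $\nu_z<0$ we have $z\le0$, and where $\nu_z>0$ we have $z>0$.
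\item $\nu_z\le C\epsilon z^{2n-1}$ at boundary points with $0<z\le\ell$.
\item There is a vector field $Y$ with $|Y|+|DY|\le C$ on $\Omega$ and $\langle Y,\nu\rangle\ge c$ on $\partial\Omega$.
\item $\Omega$ contains $\{|x|^2<1-\epsilon\}\times(0,\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $m=(2n+2)G^{2n+1}$. Then $\bn P=(2(1+m)x,\,m\gamma')$, and $|\bn P|\le C$ on $\Omega$.

On $\{z=0\}$ we have $P=y^{2n+2}-y$. For $0\le y\le1$ this is non-positive, and it vanishes only when $|x|=1$ or $x=0$. On $\partial D$ we have $m=0$, so $\nu$ is horizontal. This proves (a).

On $\partial\Omega$ we have $\gamma(z)=y\pm y^{1/(2n+2)}$, where the sign is that of $G$. This is also the sign of $\nu_z$, and (b) follows. When $G>0$ we also obtain $G\le\gamma(z)$.

For (d), let $Y=(x,\beta(z))$, where $\beta$ is a fixed smooth non-decreasing function equal to $-8$ for $z\le0$ and to $1$ for $z\ge1$. Then
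\[
\langle Y,\bn P\rangle=2(1+m)|x|^2+m\gamma'\beta .
\]
Consider three cases on $\partial\Omega$.
\begin{itemize}
\item If $G\le0$, then $z\le0$, and this is at least $2|x|^2+2|m|$.
\item If $G>0$ and $z\ge\ell$, it is at least $2|x|^2+m/2$.
\item If $G>0$ and $z\le\ell$, then $G\le\epsilon$, so it is at least $2-C\epsilon$.
\end{itemize}
Since $|x|^2+G^{2n+2}=1$, either $|x|^2\ge\frac12$ or $|m|\ge n+1$. So $\langle Y,\bn P\rangle\ge1$ in every case. This proves (d), and it shows that $|\bn P|\ge c$ on $\partial\Omega$.

At a boundary point with $0<z\le\ell$ we have $0<G\le\gamma(z)\le\min\{\epsilon,2z\}$. Hence $\nu_z\le CG^{2n+1}\le C\epsilon z^{2n-1}$, which is (c).

Finally, if $0<z<\ell$ and $y>\epsilon$, then $|G|<y$, so $P<0$. This is (e).
\end{proof}

\subsection{Hypersurfaces of bounded area}
Let $\Gamma$ be a compact, connected, immersed FBMH in $\Omega$ with $|\Gamma|\le\Lambda:=k|D|$. The function $z$ is harmonic on $\Gamma$ and $\partial_\nu z=\nu_z$. Hence $\int_{\partial\Gamma}\nu_z=0$. Define
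\[
F=\int_{\partial\Gamma}\max\{\nu_z,0\},\qquad h=\max_\Gamma z .
\]

\begin{lemma}\label{lem:height}
If $F>0$, then $0<h\le C\Lambda$ and $h^{2n-1}\le C\Lambda^{2n-1}F$.
\end{lemma}
\begin{proof}
The function $\nu_z$ takes both signs on $\partial\Gamma$. By Lemma \ref{lem:domain}(b) and connectedness, $h>0$ and $z(\Gamma)\supset[0,h]$. For almost every $t$, the divergence theorem on $\{z>t\}$ gives
\begin{equation}\label{eq:flux}
\int_{\Gamma\cap\{z=t\}}|\nabla z|=\int_{\partial\Gamma\cap\{z>t\}}\nu_z\le F .
\end{equation}

Fix $t_0\in[0,h]$. Let $U_s=\Gamma\cap\{|z-t_0|<s\}$ and $a(s)=|U_s|$, so that $a(s)>0$ for $s>0$. Let $b(s)$ be the $(n-1)$-dimensional area of $\Gamma\cap\{|z-t_0|=s\}$. The following inequalities hold for almost every $s$.

Integrating $\dv_\Gamma Y$ over $U_s$ gives $|\partial\Gamma\cap U_s|\le C(a+b)$. The Michael-Simon inequality \cite{MS} then gives $a^{(n-1)/n}\le C(a+b)$. So there is $a_0>0$ such that
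\[
b\ge ca^{(n-1)/n}\qquad\text{whenever }a\le a_0 .
\]
The coarea formula, the Cauchy-Schwarz inequality and \eqref{eq:flux} give
\[
a'\ge b,\qquad a'\ge b^2/(2F).
\]
The function $a$ is non-decreasing, so these differential inequalities can be integrated. The first gives
\begin{equation}\label{eq:slab1}
a(s)\ge\min\{a_0,cs^n\}.
\end{equation}
If $a(2s)<a_0$, then $b\ge cs^{n-1}$ almost everywhere on $[s,2s]$. So the second gives
\begin{equation}\label{eq:slab2}
a(2s)\ge\min\{a_0,cs^{2n-1}/F\}.
\end{equation}

By \eqref{eq:slab1} and \eqref{eq:slab2}, we have $a(2s)\ge a_0$ for every $t_0\in[0,h]$, both when $s=C$ and when $s=(CF)^{1/(2n-1)}$. There are at least $h/(4s)$ disjoint open slabs of half-width $2s$ centered in $[0,h]$. Hence $h\le4s\Lambda/a_0$ for both values of $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}
Part (i) is Lemma \ref{lem:domain}(a).

For (ii), choose $\ell$ larger than the bound $C\Lambda$ of Lemma \ref{lem:height}. Lemma \ref{lem:domain}(d) gives $|\partial\Gamma|\le C\Lambda$. If $F>0$, then Lemma \ref{lem:domain}(c) and Lemma \ref{lem:height} give
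\[
F\le C\epsilon h^{2n-1}|\partial\Gamma|\le C\epsilon\Lambda^{2n}F .
\]
This is impossible when $\epsilon$ is small. So $F=0$, and $\nu_z=0$ on $\partial\Gamma$. Thus $\partial\Gamma\subset\partial D$, and the maximum principle gives $z=0$ on $\Gamma$. Then $\Gamma$ covers $D$, so $\Gamma=D$.

For (iii), fix $j\le k$. As in \cite{MN}, the map
\[
[a_0:\dots:a_j]\longmapsto\partial\{(x,z)\in\Omega:a_0+a_1z+\dots+a_jz^j<0\}
\]
is a $j$-sweepout. Each slice consists of at most $j$ horizontal sections, and each section has area at most $|D|$. So $\omega_j\le j|D|$. By Theorem \ref{thm:realize}(a) and part (ii), $\omega_j$ is an integer multiple of $|D|$, and only a multiple of $D$ can realize it.

It remains to show that $\omega_j>(j-1)|D|$. We use the bisection argument of Gromov and Guth \cite{Gu}. Let $B=\{|x|^2<1-\epsilon\}$ and
\[
U_i=B\times\big((i-1)\ell/k,\ i\ell/k\big),\qquad1\le i\le j .
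\]
These sets lie in $\Omega$ by Lemma \ref{lem:domain}(e). Given a $j$-sweepout, consider the map $E\mapsto(|E\cap U_i|-\frac12|U_i|)_{i\le j}$ on the induced double cover of its domain. This map is odd, so it has a zero because $\lambda^j\ne0$. Hence some slice $\partial E$ bisects every $U_i$.

Put $\eta=1/(8k)$. We claim that, for large $\ell$, the perimeter of $E$ in each $U_i$ is at least $(1-2\eta)|B|$. We may assume that it is at most $|B|$. Let $v(t)$ be the fraction of $B\times\{t\}$ occupied by $E$. The relative isoperimetric inequality in $B$ gives $\int\min\{v,1-v\}\,dt\le C$. The mean of $v$ is $\frac12$, over an interval of length $\ell/k$. So for large $\ell$, both $\{v\le\eta\}$ and $\{v\ge1-\eta\}$ have positive measure. The perimeter is at least $|B|$ times the total variation of $v$, and the claim follows.

Therefore $\omega_j\ge j(1-2\eta)|B|>(j-1)|D|$ for small $\epsilon$.

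Finally, the horizontal sections form a one-parameter sweepout with integer coefficients as well. So the positive width in \cite{LZ} is at most $|D|$. By (ii), the corresponding min-max hypersurface is $D$.\qed

\section{Generic domains}\label{sec:generic}
We prove Theorem \ref{thm:generic}. By a \emph{solution for $f$} we mean a compact connected embedded minimal hypersurface $\Sigma\subset\R^{n+1}$ with $\partial\Sigma\subset\partial\Omega_f$, whose outward conormal is the outward normal of $\Omega_f$. We do not require that $\Sigma\subset\Omega_f$. The pairs $(f,\Sigma)$, with the smooth topology on $\Sigma$, form a second countable space.

Every solution has non-empty boundary. A non-trivial Jacobi field cannot vanish identically on the boundary, since its Cauchy data would then vanish. The same holds on the double cover.

A variation of $f$ moves $\partial\Omega_f$ with some normal speed $a$. The speeds that come from $\mathfrak B$ are dense in $C^\infty(\partial\Omega_f)$. Each condition that we impose on $a$ below is open. So it suffices to find smooth speeds that satisfy it.

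\smallskip
\noindent{\bf Step 1: Jacobi fields on $\Sigma$.}
Fix a pair $(f_0,\Sigma_0)$. For $f$ near $f_0$, identify $\Omega_f$ with $\Omega_{f_0}$ by ambient diffeomorphisms that depend smoothly on $f$. As in \cite{ACS}, the solutions near $\Sigma_0$ correspond to the small zeros $u\in C^{2,\alpha}$ of a map $\Psi(f,u)$, whose components are the mean curvature and the deviation from a right contact angle. At a zero, $D_u\Psi$ is the Jacobi operator together with its boundary condition. It is Fredholm of index zero, and its cokernel is dual to the space of Jacobi fields.

If $a=0$ on $\partial\Sigma_0$, then moving the boundary with speed $a$ changes the contact angle of $\Sigma_0$ at the rate $\pm\partial_{\mathbf n}a$. The pairing of this variation with a Jacobi field $\phi$ is $\pm\int_{\partial\Sigma_0}\phi\,\partial_{\mathbf n}a$. Since $\partial_{\mathbf n}a$ is arbitrary, these variations span the cokernel. So there is a finite-dimensional subspace $E\subset\mathfrak B$ such that $(e,u)\mapsto\Psi(f+e,u)$ is a submersion near $(0,0)$, for all $f$ near $f_0$.

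The zero set of this map is a manifold of dimension $\dim E$. Apply Sard's theorem to its projection to $E$. For almost every small $e$, no solution for $f+e$ near $\Sigma_0$ has a non-trivial Jacobi field.

Now restrict $f$ and $u$ to small closed neighborhoods of $f_0$ and $0$. The set of $f$ for which some such solution has a non-trivial Jacobi field is closed, by elliptic compactness. We have just shown that it has empty interior. Countably many of these neighborhoods cover all pairs. So, for $f$ outside a meager set, no solution has a non-trivial Jacobi field.

By the implicit function theorem, the pairs without non-trivial Jacobi fields lie on countably many differentiable branches $f\mapsto\Sigma(f)$. Each branch is defined on an open subset of $\mc U$. It remains to treat a single branch.

\smallskip
\noindent{\bf Step 2: double covers.}
Suppose that the hypersurfaces of the branch are one-sided. The set of $f$ for which the double cover of $\Sigma(f)$ has a non-trivial Jacobi field is closed in the domain of the branch.

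At such an $f$, choose $a$ equal, near $\partial\Sigma(f)$, to the squared distance to $\partial\Sigma(f)$ in $\partial\Omega_f$. To first order, $\Sigma(f)$ does not move, while $\mathrm{II}(\mathbf n,\mathbf n)$ changes at the rate $-2$. So the derivative of the second variation of the double cover is $\phi\mapsto2\int_\partial\phi^2$, which is positive definite on the kernel.

Positive definiteness persists for nearby speeds coming from $\mathfrak B$. Along such a direction the kernel is trivial for all small non-zero times. So the set in question is nowhere dense.

\smallskip
\noindent{\bf Step 3: touching.}
Parametrize the branch by a fixed manifold, and let $K$ be a compact subset of its interior. Let $Z_K$ be the set of $f$ for which $\Sigma(f)\subset\Omega_f$ and some point $p$ of $K$ lies on $\partial\Omega_f$. This set is closed in the domain of the branch.

Given $f\in Z_K$, choose $a$ with $a(p)<0$ and $a=0$ near $\partial\Sigma(f)$. To first order, $\Sigma(f)$ does not move, while the boundary moves inward at $p$. So $p$ leaves the domain with positive speed. The same is true for nearby speeds coming from $\mathfrak B$. Hence $Z_K$ is nowhere dense. Countably many sets $K$ exhaust the interior.

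\smallskip
The three steps show that, for $f$ outside a meager set, every FBMH in $\Omega_f$ is non-degenerate and proper. Let $n\le6$. Corollary \ref{cor:bumpy} then gives infinitely many FBMHs. By Theorems \ref{thm:cpt} and \ref{thm:jacobi}, every sequence of FBMHs with bounded area and index has a constant subsequence. So there are only finitely many under given bounds.\qed

\end{document}
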